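\documentclass[11pt]{amsart}

\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\d{\delta}
\def\k{\kappa}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\fp{\mathfrak{p}}
\def\fn{\mathfrak{n}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title{Commensurability problem for 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm which decides whether two closed 3-manifolds,
orientable or not, have homeomorphic finite covers. Boundary tori and
Klein bottles are allowed. One case is left out, that in which both
manifolds have a non-geometric summand built entirely from arithmetic
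hyperbolic pieces. For graph manifolds we obtain a complete
classification: commensurability is equivalent to the existence of a
positive solution of an explicit linear system.
\end{abstract}

\maketitle

\section*{Introduction}

The classical decision problems are now well understood in dimension~3;
see the survey \cite{afw}. The word problem is solvable in all 3-manifold
groups. Pr\'eaux solved the conjugacy problem, first for orientable
manifolds \cite{pr1} and then, by descending from the orientation cover,
for non-orientable ones \cite{pr2}. The membership problem is solvable
\cite{fw}, and so is the homeomorphism problem for closed orientable
manifolds \cite{kup,mat,ss}. Much of this theory compares a manifold with
its finite covers. We are concerned here with the classification of
3-manifolds up to finite covers.

Two manifolds are {\sl commensurable} if they have homeomorphic finite
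covers. A solution to the {\sl commensurability problem} is an algorithm
which decides this from two triangulations. If a common cover exists, a
search through all covers finds it. The difficulty is to know when to stop.

For geometric manifolds the answer is known: see \cite{neu} for Seifert and
$Sol$ manifolds, and \cite{mr,ghh} for hyperbolic ones. Much less is known
in the non-geometric case. Neumann \cite{neu} introduced commensurability
invariants of graph manifolds, and classified those with the simplest
decomposition graphs. Behrstock and Neumann showed that all closed
non-geometric graph manifolds have quasi-isometric groups \cite{bn1}. In
\cite{bn2} they extended the quasi-isometric classification to manifolds
without too many arithmetic pieces, and obtained partial results on
commensurability. Casals-Ruiz, Kazachkov and Zakharov \cite{ckz1,ckz2}
studied right-angled Artin groups defined by trees, which are groups of
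graph manifolds. They found a linear system whose solvability is necessary
for commensurability, and used it to settle several families. To our
knowledge no algorithm was known, even for graph manifolds.

Our strategy is to describe common covers by an infinite linear system, and
then to make this system finite. The first step combines the labelling of
tori by linear maps, which comes from \cite{bn2}, with a counting argument
in the spirit of Leighton \cite{lei} and a theorem of Wise. The second step
rests on two observations. On a Seifert piece, the ratio of the two degrees
along the fibre can take infinitely many values, but by convexity two
extreme values always suffice. An arithmetic piece has infinitely many
inequivalent commensurations, but any single cusp detects their size, so
that a bound propagates from one piece to the next.

By a {\sl 3-manifold} we mean a compact connected $PL$ manifold of
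dimension 3, orientable or not, whose boundary is a possibly empty union of
tori and Klein bottles. It is given by a triangulation. We use the
geometrization theorem freely, and refer to \cite{book} for background. A
manifold is {\sl hyperbolic} if its interior has a complete hyperbolic
metric of finite volume. An orientable irreducible manifold is {\sl
geometric} if it is hyperbolic, Seifert fibred, or modelled on $Sol$.

\section{Statement of the results}

Call a 3-manifold {\sl exceptional} if one of its orientable finite covers
has a prime summand with at least one JSJ torus, all of whose pieces are
arithmetic hyperbolic manifolds. This property is a commensurability
invariant, and we shall see that it is decidable. Our main result is the
following.

\begin{thm}\label{main}
There is an algorithm which, given two 3-manifolds that are not both
exceptional, decides whether they are commensurable and, if so, produces a
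common finite cover.
\end{thm}

The theorem covers all geometric manifolds, arithmetic or not, all
irreducible manifolds with at least one Seifert or non-arithmetic piece in
their geometric decomposition, and all connected sums of these. By Reid's
theorem \cite{reid}, it covers the exterior of every knot which is not a
satellite of the figure-eight knot. We do not settle the case of two
exceptional manifolds. The group-theoretic version reads as follows.

\begin{thm}\label{groups}
There is an algorithm which, given two closed 3-manifolds that are not both
exceptional, decides whether their fundamental groups have isomorphic
subgroups of finite index.
\end{thm}

For graph manifolds the criterion is explicit. We need some notation, which
is used throughout the paper.

An oriented irreducible 3-manifold $M$ is {\sl standard} if it has at least
one JSJ torus, and each piece is either hyperbolic or a product
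$X_a=F_a\times S^1$, with $F_a$ an oriented surface of positive genus. We
fix such product structures, compatible with the orientation, and put
$\chi_a=\chi(F_a)<0$. Every non-geometric orientable irreducible manifold
has a standard finite cover (cf.\ \cite{book}). A finite cover of a
standard manifold is standard, and its JSJ tori are the preimages of the
JSJ tori.

A {\sl side} is a boundary torus $\e$ of a piece. It is {\sl free} if it
lies in $\partial M$. Otherwise it is glued to an opposite side $\bar\e$,
and we identify $H_1(\e)$ with $H_1(\bar\e)$. If $\e$ is a side of $X_a$,
then $H_1(\e)$ has the basis $(s_\e,h_a)$ given by $\partial F_a$ and by
the fibre. If moreover $\bar\e$ is a side of a Seifert piece $X_b$, write
$$h_b=p_\e s_\e+q_\e h_a .$$
Then $p_\e\neq0$, and $p_{\bar\e}=p_\e$ because the gluing reverses the
boundary orientations. When $X_a$ has no hyperbolic neighbour, put
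$$\k_a=0\ \hbox{ if $X_a$ has a free side},\qquad
\k_a=\frac1{\chi_a}\sum_{\e\subset\partial X_a}\frac{q_\e}{p_\e}
\ \hbox{ otherwise.}$$
Reversing the orientation of $M$ changes the sign of every $\k_a$.

Let $M$ and $M'$ be standard graph manifolds. Primed symbols refer to $M'$.
For $i,j\in\{0,1\}$, introduce an unknown $Y^i_{aa'}$ for each pair of
pieces, and an unknown $Z^{ij}_{\e\e'}$ for each pair of non-free sides.
For all $a,a'$, with $\e$ and $\e'$ ranging over the non-free sides of
$X_a$ and $X'_{a'}$, impose
\begin{gather}
Z^{ij}_{\bar\e\bar\e'}=Z^{ji}_{\e\e'},\tag{L1}\\
\sum_{\e'}Z^{i0}_{\e\e'}=Y^i_{aa'}\quad\hbox{for each }\e,\tag{L2}\\
\sum_{\e}\Big|\frac{p_{\e'}}{p_\e}\Big|\,Z^{i1}_{\e\e'}
=\frac{\chi_a}{\chi_{a'}}\,Y^i_{aa'}\quad\hbox{for each }\e',\tag{L3}\\
\k_a\,Z^{1j}_{\e\e'}=\k_{a'}\,Z^{0j}_{\e\e'},\tag{L4}
\end{gather}
and $Z^{ij}_{\e\e'}=0$ if exactly one of $X_a,X'_{a'}$ has a free side. A
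solution is {\sl positive} if it is non-zero and, for each pair $(\e,\e')$,
the four numbers $Z^{ij}_{\e\e'}$ are all positive or all zero.

\begin{thm}\label{graph}
Two standard graph manifolds $M$ and $M'$ are commensurable if and only if,
for one of the two orientations of $M'$, this system has a positive
solution.
\end{thm}

The system is the analogue for graph manifolds of the one in
\cite{ckz1,ckz2}, and the point of the theorem is its sufficiency. The
condition is tested by linear programming: find the unknowns which vanish
on all non-negative solutions, set the rest of their quadruples to zero,
and repeat. For example, for closed manifolds with two pieces $X_a,X_b$
and one torus, the theorem says that the unordered pair
$\{|p_\e|\chi_b\k_a,\ |p_\e|\chi_a\k_b\}$, up to a common sign, is a
complete invariant (compare \cite{neu}).

\section{Some finiteness results for hyperbolic manifolds}

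We use the following known algorithms. For an orientable 3-manifold one can
compute the prime and JSJ decompositions, the Seifert invariants of the
pieces and the gluing maps \cite{jt,mat,kup}. For a hyperbolic manifold one
can compute the holonomy, as matrices with algebraic entries, and one can
list all isometries between two hyperbolic manifolds \cite{man,kup}. From
the holonomy one computes the invariant trace field and quaternion algebra,
and decides arithmeticity \cite{cghn,mr}. The volume is bounded above by a
fixed multiple of the number of tetrahedra. We fix a rational number
$v_0>0$ which is smaller than the covolume of every lattice in
$\PSL_2(\C)$.

Let $X,X'$ be oriented hyperbolic manifolds with groups
$\G,\G'\subset\PSL_2(\C)$. Suppose that $g\in\PSL_2(\C)$ is such that
$\G_g=\G\cap g^{-1}\G'g$ has finite index in $\G$. The compact manifold $P$
with group $\G_g$ comes with orientation-preserving coverings
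$\pi:P\to X$ and $\pi':P\to X'$. We call $P$ a {\sl primitive} common cover
and put $\deg P=\deg\pi$. By Mostow--Prasad rigidity, every connected
common cover of $X$ and $X'$ with orientation-preserving projections
factors, up to homotopy, through a primitive one. Since
$\deg\pi'=\deg\pi\cdot\vol X/\vol X'$, one can compute a finite list of
common covers containing all primitive ones of degree at most a given
bound.

\begin{lem}\label{nonarith}
If $X$ is not arithmetic, every primitive common cover satisfies
$\deg P\le \vol(X')/v_0$.
\end{lem}

\noindent{\sl Proof.} By a theorem of Margulis \cite{mar}, the
commensurator $\Delta$ of $\G$ in $\PSL_2(\C)$ is a lattice. It contains
$\G$ and $g^{-1}\G'g$, so
$[\G:\G_g]\le[\Delta:g^{-1}\G'g]\le\vol(X')/v_0$.\hfill$\square$\medskip

For arithmetic manifolds there is no such bound. However the degree can be
read on any one cusp. For a boundary torus $T$ of $P$, put
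$$J(T)=\deg(\pi'|_T)\,/\deg(\pi|_T).$$

\begin{lem}\label{arith}
Let $X,X'$ be arithmetic, and let $\e$ be a boundary torus of $X$. One can
compute a constant $C$ such that every primitive common cover $P$ has a
boundary torus $T$ over $\e$ with $\deg P\le C\,J(T)^{-4}$.
\end{lem}

\noindent{\sl Proof.} We may assume that $X'$ has boundary and that $X,X'$
have the same invariant trace field $K$, as otherwise there is no common
cover. The field $K$ is imaginary quadratic. Let $\cO$ be its ring of
integers and $\G_0=\PSL_2(\cO)$. Conjugate $\G$ and $\G'$ so that
$0,1,\infty$ are cusps of each. Then both groups are commensurable with
$\G_0$ and have $\mathbb P^1(K)$ as their set of cusps
\cite[\S8.2]{mr}. Hence any $g$ defining a primitive cover is represented
by a matrix in $\GL_2(K)$.

The index $[\G:\G\cap\G_0]$ is computed by coset enumeration, and it bounds
$[\G_0:\G\cap\G_0]$ through volumes. The same holds for $\G'$. Let $I$ be
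an integer bounding these four indices.

For a non-zero vector or matrix $y$ over $K$, let $c(y)$ be the fractional
ideal generated by its entries. We write $\Nm$ for the norm. The ideal
$\fn=\det(g)\,c(g)^{-2}$ is integral, and $c(g^{-1})=c(g)/\det g$. So if
$\gamma\in\SL_2(\cO)$ is congruent to $1$ modulo $\fn$, the matrix
$g(\gamma-1)g^{-1}$ has entries in $\cO$. Therefore
$[\G_0:\G_0\cap g^{-1}\G_0g]\le\Nm(\fn)^4$, and
\begin{equation}\label{degree}
\deg P\le I^2\Nm(\fn)^4 .
\end{equation}

The unipotent matrices fixing a vector $x\in K^2\setminus\{0\}$ are the
maps $u_x(z):y\mapsto y+z\det(x,y)\,x$. Such a matrix lies in $\SL_2(\cO)$
exactly when $z\in c(x)^{-2}$, and $g\,u_x(z)\,g^{-1}=u_{gx}(z/\det g)$.
Let $T_x$ be the boundary torus of $P$ at the cusp $[x]$. Then $J(T_x)$ is
the ratio of the covolumes of the unipotent lattices of $g\G g^{-1}$ and of
$\G'$ at $[gx]$. Comparing $\G$ and $\G'$ with $\G_0$, we get
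\begin{equation}\label{jac}
J(T_x)\le I^2\,\frac{\Nm c(gx)^2}{\Nm(\det g)\,\Nm c(x)^2}.
\end{equation}

Fix $x=(x_1,1)$ representing the cusp $\e$, and put $y=(I!,0)$. The group
$\G$ contains the translations by $I!\,\cO$. So for every $z\in\cO$ the
vector $x+zy$ represents $\e$, and $c(x+zy)=c(x)$. Let $W$ be the matrix
with columns $x,y$. It does not depend on $g$. We claim that
\begin{equation}\label{crt}
c\big(g(x+zy)\big)=c(gW)\quad\hbox{for some }z\in\cO .
\end{equation}
At a prime $\fp$ where $gW\in\GL_2(\cO_\fp)$, both sides are trivial for
every $z$. At each of the finitely many other primes, require
$z\equiv0\pmod\fp$ if the valuation of $c(gx)$ is at most that of $c(gy)$,
and $z\equiv1\pmod\fp$ otherwise. Then the left side has the smaller of
these two valuations, as required. The Chinese remainder theorem
provides~$z$.

Finally $c(g)\subset c(gW)\,c(W^{-1})$, so
$\Nm c(gW)\le\Nm c(g)/\Nm c(W^{-1})$. For $T=T_{x+zy}$, (\ref{jac}) and
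(\ref{crt}) give $J(T)\le C_1/\Nm(\fn)$, where
$C_1=I^2\big(\Nm c(W^{-1})\Nm c(x)\big)^{-2}$. By (\ref{degree}) we may
take $C=I^2C_1^4$.\hfill$\square$

\section{Checking for common covers of standard manifolds}

For oriented 3-manifolds $M,M'$, an {\sl oriented common cover} is a
compact oriented manifold $N$, not necessarily connected, with
orientation-preserving coverings $\pi:N\to M$ and $\pi':N\to M'$. Let
$\cD(M,M')\subset\Q^2$ consist of $0$ and of the positive rational
multiples of the pairs $(\deg\pi,\deg\pi')$. Taking disjoint unions shows
that it is a convex cone. In this section we determine it when $M$ and $M'$
are standard.

We need two results on covers with prescribed boundary. The first is the
cusp covering conjecture of \cite{bn2} in dimension 3. It follows from the
work of Wise \cite{wise}; see \cite[Proposition 4.6]{pw}.

\begin{lem}\label{wise}
Let $P$ be an orientable hyperbolic manifold with boundary tori $T_i$.
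There are finite index subgroups $\Lambda_i^\circ\subset\pi_1(T_i)$ such
that, for any finite index subgroups $\Lambda_i\subset\Lambda_i^\circ$,
there is a finite cover of $P$ in which every boundary torus over $T_i$
corresponds to $\Lambda_i$.
\end{lem}

The second is well known (cf.\ \cite{neu2}).

\begin{lem}\label{surf}
Let $F$ be a compact oriented surface of positive genus and let $n>0$ be
even. Suppose given a partition of $n$ for each boundary component, the
total number of parts being even. Then $F$ has a connected cover of degree
$n$ with these boundary degrees.
\end{lem}

\noindent{\sl Proof.} Choose permutations with the given cycle types. Their
product is even, hence a product of two $n$-cycles \cite{ber}, hence a
commutator $[\alpha,\beta]$ with $\alpha$ an $n$-cycle. Sending the
generators of one handle to $\alpha,\beta$, and those of the other handles
to $1$, gives a transitive representation of
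$\pi_1(F)$.\hfill$\square$\medskip

Let $M$ and $M'$ be standard. For a side $\e$, let $L_\e=H_1(\e;\Z)$ and
$V_\e=L_\e\otimes\Q$, with the boundary orientation. A {\sl label} is a
triple $x=(\e,\e',A)$, where $\e,\e'$ are sides of $M,M'$ and
$A:V_\e\to V_{\e'}$ is an orientation-preserving isomorphism. We write
$J(x)>0$ for the determinant of $A$ in oriented bases of the lattices. If
both sides are non-free, we put $\bar x=(\bar\e,\bar\e',A)$.

A label is {\sl admissible} if both sides are non-free and each of
$x,\bar x$ satisfies the following: either its two sides lie on hyperbolic
pieces, or they lie on Seifert pieces $X_a,X'_{a'}$ and $Ah_a\in\Q h_{a'}$.
In the Seifert case we write
$$Ah_a=r(x)\,h_{a'},\qquad As_\e=t(x)\,s_{\e'}+u(x)\,h_{a'},$$
so that $J(x)=r(x)t(x)$. We say that $x$ has {\sl type} $(a,a',r(x))$.

A {\sl block} is a connected oriented common cover $(Q,\pi,\pi')$ of a
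piece of $M$ and a piece of $M'$. A boundary torus $T$ of $Q$ has the label
$x=(\pi(T),\pi'(T),\pi'_*\pi_*^{-1})$, and
$\deg(\pi'|_T)=J(x)\deg(\pi|_T)$. Let $w_Q(x)$ be the sum of the
$\deg(\pi|_T)$ over the tori $T$ with label $x$.

A {\sl hyperbolic type} is a primitive common cover of two hyperbolic
pieces, each boundary torus of which either has an admissible label or
covers two free sides. A {\sl Seifert type} is a triple $(a,a',r)$ with
$r\in\Q\setminus\{0\}$. A {\sl weighting} is a pair of finitely supported
functions with values in $\Q_{\ge0}$, a function $w$ on admissible labels
and a function $m$ on types. It is {\sl balanced} if
\begin{gather}
w(x)=w(\bar x)\quad\hbox{for all }x,\tag{B}\\
w(x)=\sum_P m(P)\,\frac{w_P(x)}{\deg P}
\quad\hbox{if $x$ lies on hyperbolic pieces},\tag{H}
\end{gather}
and if for each Seifert type $\tau=(a,a',r)$ the following hold, the sums
being over admissible labels of type $\tau$:
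\begin{gather}
\sum_{x=(\e,\cdot,\cdot)}w(x)=m(\tau)
\quad\hbox{for each non-free side $\e$ of }X_a,\tag{S1}\\
\sum_{x=(\cdot,\e',\cdot)}w(x)J(x)=|r|\,\frac{\chi_a}{\chi_{a'}}\,m(\tau)
\quad\hbox{for each non-free side $\e'$ of }X'_{a'},\tag{S2}\\
\sum_x w(x)u(x)=0\quad\hbox{if neither piece has a free side},\tag{S3}
\end{gather}
and $m(\tau)=0$ if exactly one of the two pieces has a free side. Fix
non-free sides $\e_0$ of $M$ and $\e_0'$ of $M'$. The {\sl degree} of the
weighting is the pair
$$\Big(\sum_{x=(\e_0,\cdot,\cdot)}w(x),\
\sum_{x=(\cdot,\e'_0,\cdot)}w(x)J(x)\Big).$$

\begin{prop}\label{glue}
The cone $\cD(M,M')$ is the set of degrees of balanced weightings. A
non-zero balanced weighting has non-zero degree.
\end{prop}

\noindent{\sl Proof.} Let $(N,\pi,\pi')$ be an oriented common cover. By
uniqueness of the JSJ decomposition, we may assume after an isotopy that
the JSJ tori of $M$ and $M'$ have the same preimage. The pieces $Q$ of $N$
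are then blocks. Put $w=\sum_Qw_Q$, restricted to admissible labels. We
assign a type to each $Q$, and let $m(\tau)$ be the sum of the
$\deg(\pi|_Q)$ over the pieces of type $\tau$.

If $Q$ is hyperbolic, its type is the primitive cover $P$ through which it
factors. Then $w_Q/\deg(\pi|_Q)=w_P/\deg P$, which gives (H).

Suppose that $Q$ covers $X_a$ and $X'_{a'}$, with degrees $d$ and $d'$. The
centre of $\pi_1(Q)$ is infinite cyclic. A generator maps to $h_a^f$ and to
$h_{a'}^{f'}$, and we give $Q$ the type $(a,a',r)$ with $r=f'/f$. Every
boundary label of $Q$ sends $h_a$ to $rh_{a'}$. The quotient of $\pi_1(Q)$
by its centre has index $d/|f|$ in $\pi_1(F_a)$ and index $d'/|f'|$ in
$\pi_1(F'_{a'})$. Comparing Euler characteristics gives
$d'=|r|\,d\,\chi_a/\chi_{a'}$, whence (S1) and (S2).

Let $z,z'$ be the cohomology classes of the projections of $X_a,X'_{a'}$
onto $S^1$. The class $\pi^*z\cup\pi'^*z'$ evaluates to zero on
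$\partial Q$, and to $-u(x)\deg(\pi|_T)$ on a torus $T$ with label $x$.
This gives (S3). Finally each JSJ torus of $N$ has admissible labels
$x,\bar x$ on its two sides and contributes equally to both, which gives
(B). The degree of $(w,m)$ is $(\deg\pi,\deg\pi')$.
\smallskip

Conversely, let $(w,m)$ be a non-zero balanced weighting. We first supply
labels for the free sides. Let $\tau=(a,a',r)$ have $m(\tau)>0$, and
suppose that $X_a$ and $X'_{a'}$ have $j\geq1$ and $j'\geq1$ free sides. To
each pair of free sides attach a label of type $\tau$ with weight
$m(\tau)/j'$, choosing $t$ so that
$rt=j'|r|\chi_a/(j\chi_{a'})$. Give all these labels the same value of $u$,
chosen so that $\sum w(x)u(x)=0$. Now (S1), (S2) and (S3) hold for all
sides of every Seifert type in the support.

Choose a positive integer $k$ with two properties. First, $kr(x)$, $kt(x)$
and $ku(x)$ are integers for all the labels of positive weight on Seifert
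pieces. Secondly, for every hyperbolic type $P$ in the support and every
boundary torus $T$ of $P$ over a side $\e$, the lattice $kL_\e$ lies in the
image of the subgroup $\Lambda^\circ\subset\pi_1(T)$ of Lemma~\ref{wise}.
That lemma provides a cover $\tilde P$ of $P$, each boundary torus of which
corresponds to the lattice $kL_\e$ of the side below it. Let $D_P$ be the
degree of $\tilde P$ over its piece of $M$. Choose a positive integer $\nu$
such that all the $\nu w(x)$ are even integers and all the
$\nu k^2m(P)/D_P$ are integers.

Take $\nu k^2m(P)/D_P$ copies of each $\tilde P$. Each of their boundary
tori has degree $k^2$ over $M$. By (H), exactly $\nu w(x)$ of them have a
given admissible label $x$ on hyperbolic pieces.

Next let $\tau=(a,a',r)$ have $m(\tau)>0$. Put
$$n=k\nu\,m(\tau),\qquad n'=n\chi_a/\chi_{a'}.$$
By (S1), (S2) and Lemma~\ref{surf}, there are connected covers of $F_a$ and
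of $F'_{a'}$, of degrees $n$ and $n'$, with $\nu w(x)$ boundary curves for
each label $x=(\e,\e',A)$ of type $\tau$. In the first cover these curves
lie over $s_\e$ with degree $k$. In the second they lie over $s_{\e'}$ with
degree $k|t(x)|$. The two covers have the same Euler characteristic and the
same number of boundary curves. So we may identify them with one surface
$F$, by a homeomorphism which respects the labels and which preserves or
reverses orientation according to the sign of $r$. Let $\psi,\psi'$ be the
two projections, and orient $F$ by $\psi$.

By (S3) there is a map $\theta:F\to S^1$ of degree $ku(x)$ on each boundary
curve with label $x$. On $Q=F\times S^1$ define
$$\pi(y,\zeta)=\big(\psi(y),\zeta^k\big),\qquad
\pi'(y,\zeta)=\big(\psi'(y),\theta(y)\,\zeta^{kr}\big).$$
These are orientation-preserving coverings. Since $t(x)$ has the sign of
$r$, a boundary curve with label $x$ maps to $ks_\e$ and to
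$kt(x)s_{\e'}+ku(x)h_{a'}$. The fibre maps to $kh_a$ and to $krh_{a'}$. So
$Q$ has $\nu w(x)$ boundary tori with label $x$, each corresponding to the
lattice $kL_\e$.

By (B), we can pair the tori with an admissible label $x$ with the tori
with label $\bar x$. Two paired tori are the same cover of a JSJ torus of
$M$. We glue them by a lift of the gluing map, so that the maps $\pi$ fit
together. On a glued torus, the two restrictions of $\pi'$ are coverings
which induce the same map on $H_1$. They therefore differ by a
homeomorphism isotopic to the identity, and we make them agree by changing
$\pi'$ in a collar. The result is a non-empty oriented common cover. Its
pair of degrees is $\nu k^2$ times the degree of
$(w,m)$.\hfill$\square$\medskip

We now make the system finite. Let $x=(\e,\e',A)$ be an admissible label
with Seifert pieces on both sides of the torus. Put $r=r(x)$ and
$\bar r=r(\bar x)$. Applying $A$ to $h_b=p_\e s_\e+q_\e h_a$ gives
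\begin{equation}\label{ss}
t(x)=\bar r\,\frac{p_{\e'}}{p_\e},\qquad
J(x)=r\bar r\,\frac{p_{\e'}}{p_\e},\qquad
u(x)=\frac{\bar r\,q_{\e'}-r\,q_\e}{p_\e}.
\end{equation}
Thus these labels correspond bijectively to the quadruples
$(\e,\e',r,\bar r)$ with $r\bar r\,p_\e p_{\e'}>0$.

\begin{lem}\label{charge}
Let $\tau=(a,a',r)$, where neither piece has a free side or a hyperbolic
neighbour. If {\rm(S1)} and {\rm(S2)} hold and $m(\tau)>0$, then {\rm(S3)}
is equivalent to $\k_{a'}=|r|\,\k_a$.
\end{lem}

\noindent{\sl Proof.} By (\ref{ss}),
$r\,u(x)=J(x)\,q_{\e'}/p_{\e'}-r^2q_\e/p_\e$. Summing with (S1) and (S2)
gives
$r\sum_xw(x)u(x)=|r|\,\chi_a\,m(\tau)\,(\k_{a'}-|r|\k_a)$.
\hfill$\square$\medskip

Call a Seifert type $(a,a',r)$ {\sl flexible} if neither piece has a
hyperbolic neighbour and $\k_a=\k_{a'}=0$. All other types, including the
hyperbolic ones, are {\sl rigid}.

\begin{lem}\label{rigid}
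Suppose that some piece of $M$ is not an arithmetic hyperbolic manifold.
One can compute a finite set of types containing every rigid type which has
positive weight in some balanced weighting.
\end{lem}

\noindent{\sl Proof.} Let $(w,m)$ be balanced. For each hyperbolic piece
$X$ of $M$, we compute a bound $D(X)$, independent of $(w,m)$, on the
degrees of the hyperbolic types over $X$ of positive weight. If $X$ is not
arithmetic, Lemma~\ref{nonarith} provides one.

Let $X$ be arithmetic, so that it can only be matched with arithmetic
pieces of $M'$. By Lemma~\ref{arith} and (H), it is enough to find one
non-free side $\e$ of $X$ and a positive lower bound for $J(x)$ on the
labels $x=(\e,\cdot,\cdot)$ of positive weight. Let $X_1$ be the piece
containing $\bar\e$.

Suppose that $X_1$ is hyperbolic and that $D(X_1)$ is known. By (B) and
(H), $\bar x$ is the label of a boundary torus of a type of degree at most
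$D(X_1)$. Hence $J(x)\ge1/D(X_1)$.

Suppose that $X_1=X_a$ is a Seifert piece. Let $\tau=(a,a',r)$ be the type
of $\bar x$, so that $m(\tau)>0$. Consider any label $y=(\eta,\eta',A)$ of
type $\tau$ and positive weight which faces hyperbolic pieces. By (B) and
(H), the map $A$ is a similarity for the Euclidean structures of the two
cusps. Normalize these so that the lattices have covolume $1$. The ratio of
$A$ is then $J(y)^{1/2}$, and $Ah_a=rh_{a'}$, so
$$J(y)=r^2\,\|h_{a'}\|_{\eta'}^2\,/\,\|h_a\|_\eta^2 .$$
The last quotient takes finitely many values, which lie between computable
positive constants $c_-$ and $c_+$. Let $j$ and $j'$ be the numbers of
sides of $X_a$ and $X'_{a'}$ facing hyperbolic pieces. Summing (S1) and
(S2) over these sides gives
$$j'\,|r|\,\frac{\chi_a}{\chi_{a'}}\,m(\tau)=\sum_yw(y)J(y)
\le c_+r^2j\,m(\tau).$$
This is a computable positive lower bound for $|r|$, and hence for
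$J(x)\ge c_-r^2$.

Since $M$ is connected, induction on the distance to a Seifert or
non-arithmetic piece now gives $D(X)$ for all $X$. So we can list the
hyperbolic types. (It does no harm to include non-primitive covers in the
list, since they have the same $w_P/\deg P$ as primitive ones.)

Finally let $(a,a',r)$ be a rigid Seifert type of positive weight. If $X_a$
or $X'_{a'}$ has a hyperbolic neighbour, then $r=r(x)$, where $\bar x$ is a
label of a listed hyperbolic type. Otherwise neither piece has a free side,
and $|r|=\k_{a'}/\k_a$ by Lemma~\ref{charge}.\hfill$\square$\medskip

On flexible types there is no bound on $r$. The next lemma replaces it.

\begin{lem}\label{two}
Let $(w,m)$ be a balanced weighting. For every sufficiently small rational
$\d>0$ there is a balanced weighting with the same degree, and the same
weights on rigid types, in which every flexible type of positive weight has
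$|r|\in\{\d,\d^{-1}\}$.
\end{lem}

\noindent{\sl Proof.} Take $\d$ such that $\d<|r|<\d^{-1}$ for all flexible
types in the support. To such a type attach the probability measure with
mean $r$ carried by $\{\d,\d^{-1}\}$ if $r>0$, and by $\{-\d,-\d^{-1}\}$ if
$r<0$. To a rigid Seifert type attach the Dirac measure at $r$.

Redistribute the weight of each Seifert type according to its measure.
Redistribute the weight of each label $(\e,\e',r,\bar r)$ according to the
product of the measures of its two types. Leave the weights of hyperbolic
types, and of labels adjacent to a hyperbolic piece, unchanged. Then (B)
and (H) still hold. The degree is unchanged because, by (\ref{ss}), $J$ is
bilinear in $(r,\bar r)$.

At a rigid Seifert type, the coefficients of (S1), (S2) and (S3) are affine
functions of $\bar r$, by (\ref{ss}). So these equations are preserved. At
a flexible type, dividing (S2) by $|r|$ turns it into
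$$\sum_{x=(\cdot,\e',\cdot)}w(x)\,|\bar r|\,\Big|\frac{p_{\e'}}{p_\e}\Big|
=\frac{\chi_a}{\chi_{a'}}\,m(\tau).$$
This equation and (S1) do not involve $r$, and they are affine in
$|\bar r|$. So the equations at a new flexible type are non-negative
combinations of the old ones. Lastly (S3), when required, follows from
Lemma~\ref{charge}.\hfill$\square$

\begin{prop}\label{finite}
Let $M,M'$ be standard, and suppose that some piece of $M$ is not an
arithmetic hyperbolic manifold. One can compute a finite homogeneous linear
system $\Sigma_\d$, with coefficients in $\Q[\d,\d^{-1}]$ and two
distinguished unknowns $d,d'$, with the following properties.
\begin{enumerate}
\item For rational $\d\in(0,1)$, every non-negative rational solution has
$(d,d')\in\cD(M,M')$.
\item Every element of $\cD(M,M')$ arises in this way for all sufficiently
small rational $\d>0$.
\end{enumerate}
\end{prop}

\noindent{\sl Proof.} Keep the rigid types listed in Lemma~\ref{rigid}, and
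the flexible types with $|r|\in\{\d,\d^{-1}\}$. Keep the admissible labels
of the listed hyperbolic types, their opposites, and the labels
$(\e,\e',r,\bar r)$ between two retained Seifert types. Set all other
weights to zero. The balance conditions and the definition of the degree
then form a finite system. Apply Proposition~\ref{glue} and
Lemma~\ref{two}.\hfill$\square$

\section{Proof of the main result}

Call a 3-manifold {\sl prepared} if it is an oriented connected sum of
$\ell\ge0$ copies of $S^2\times S^1$ and of $k\ge0$ aspherical manifolds
$M_1,\dots,M_k$, each of which is standard, hyperbolic, a circle bundle
over an orientable surface, or a torus bundle with monodromy of trace
greater than $2$. Put $\beta(M)=k+\ell-1$.

Every 3-manifold has a prepared finite cover. Indeed, each prime summand of
an orientable cover has a regular finite cover which is $S^3$,
$S^2\times S^1$, or of one of the listed kinds. The kernel of the map from
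the fundamental group onto the product of the deck groups defines a
prepared cover. Such a cover can be found by enumeration. A prepared
manifold is exceptional exactly when some $M_i$ is standard with only
arithmetic hyperbolic pieces, so being exceptional is decidable.

The following preliminary step reduces the problem to the summands. A
similar count for free products appears in \cite{bjn}.

\begin{lem}\label{sum}
Let $M,M'$ be prepared, and put $\beta=\beta(M)$, $\beta'=\beta(M')$. They
have a non-empty oriented common cover exactly in the following cases:
\begin{enumerate}
\item both are $S^3$, or both are $S^2\times S^1$;
\item both are aspherical and $\cD(M,M')\neq\{0\}$;
\item $\beta,\beta'>0$, and there are $(d_{ij},d'_{ij})\in\cD(M_i,M'_j)$
such that
$$\sum_jd_{ij}=\beta'\ \hbox{ for all }i,\qquad
\sum_id'_{ij}=\beta\ \hbox{ for all }j.$$
\end{enumerate}
\end{lem}

\noindent{\sl Proof.} If $k\ge1$, then $M$ is obtained by gluing punctured
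copies of the $M_i$ along $\beta$ spheres. So the aspherical summands of a
connected cover $N$ of degree $d$ are covers of the $M_i$, of total degree
$d$ over each $M_i$, and $\beta(N)=d\beta$. The last formula also holds
when $k=0$. Necessity now follows from the uniqueness of the oriented prime
decomposition, after scaling the degrees $(d,d')$ to $(\beta',\beta)$ in
case~(3).

Sufficiency is clear in cases (1) and (2), and in case (3) if $k=k'=0$.
Otherwise $k,k'\ge1$. Choose oriented common covers $N_{ij}$ of $M_i,M'_j$,
possibly empty, with degrees $\lambda(d_{ij},d'_{ij})$ for one number
$\lambda>0$. By residual finiteness we may replace their components by
suitably many copies of proper covers. So we may assume that every
component has degree at least $2$ on both sides.

Puncture the $N_{ij}$ above the punctures of the $M_i$. Each of the $\beta$
spheres has $\lambda\beta'$ lifts on each of its sides, and we glue them by
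any bijection. This gives a cover of $M$. Every vertex of its dual graph
has valence at least $2$, so every component contains a non-separating
lifted sphere. If there are two components, take such a sphere in the first
and a lift of the same sphere in the second, and exchange their gluings.
This joins the two components.

Repeating this, we obtain a connected cover $N$ of $M$ whose aspherical
summands are the components of the $N_{ij}$, and with
$\beta(N)=\lambda\beta\beta'$. The same construction over $M'$ gives a
manifold with the same oriented prime
decomposition.\hfill$\square$\medskip

The geometric case is essentially known, but we need to keep track of
orientations and degrees.

\begin{lem}\label{geom}
Let $X,X'$ be aspherical summands of prepared manifolds, not both standard.
Then $\cD(X,X')$ is $\{0\}$, a rational ray, or $\{0\}\cup\Q_{>0}^2$, and
it can be computed.
\end{lem}

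\noindent{\sl Proof.} The cone is $\{0\}$ unless both manifolds are
hyperbolic, both are circle bundles, or both are $Sol$ torus bundles.

Suppose that both are hyperbolic. If $X$ is not arithmetic,
Lemma~\ref{nonarith} reduces the existence of an oriented common cover to a
finite search. If $X$ is arithmetic, such a cover exists exactly when $X'$
is arithmetic, the invariant trace fields are the same subfield of $\C$,
and the invariant quaternion algebras are isomorphic over it
\cite[Theorem 8.4.1]{mr}. This is decided by computing their ramification.
By multiplicativity of the volume, a non-zero cone is a ray, and we find it
by searching for a common cover.

Two circle bundles have an oriented common cover exactly when their bases
are both closed or both bounded, their Euler characteristics $\chi$ have
the same sign, and, in the closed case, their Euler numbers $e$ have the
same sign. Here zero counts as a sign. Two $Sol$ torus bundles are
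commensurable exactly when the eigenvalues of their monodromies generate
the same field. For both statements see \cite{neu,sco}. Orientation plays
no role for $Sol$: if $B$ is the monodromy, then
$2B-\operatorname{tr}B$ induces an orientation-reversing self-covering.

If $\chi<0$ and $e\ne0$, the number $\chi^2/e$ is multiplicative under
coverings, so a non-zero cone is a known ray. In the remaining cases every
connected common cover has an orientation-preserving self-covering of
degree greater than $1$. The ratio of the two degrees can then be
arbitrarily large or small, and by convexity a non-zero cone is
$\{0\}\cup\Q^2_{>0}$.\hfill$\square$\medskip

\noindent{\bf Proof of theorem \ref{main}.} Replace the two manifolds by
prepared covers $M,M'$. If one of them is exceptional, the other is not,
and they are not commensurable. So suppose that neither is. They are
commensurable exactly when the condition of Lemma~\ref{sum} holds for one
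of the two orientations of $M'$. Case (1) is immediate.

In cases (2) and (3), describe each cone $\cD(M_i,M'_j)$ by
Lemma~\ref{geom}, or by the system $\Sigma_\d$ of
Proposition~\ref{finite}, using one parameter $\d$ for all pairs. Add the
equation $d=1$ in case (2), and the displayed equations in case (3). We
obtain a finite Boolean combination $\Phi_\d$ of linear equations and
inequalities, with coefficients in $\Q[\d,\d^{-1}]$. For rational $\d$, it
has a rational solution as soon as it has a real one.

By Proposition~\ref{finite}, if $\Phi_\d$ is solvable for one rational
$\d\in(0,1)$, then the condition holds. Conversely, if the condition holds,
then $\Phi_\d$ is solvable for all sufficiently small rational $\d>0$. The
set of real $\d>0$ for which $\Phi_\d$ has a real solution is
semialgebraic. So the condition holds exactly when this set contains an
interval $(0,\d_0)$. This is decidable by Tarski's theorem \cite{tar}.

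When the answer is positive, a search through pairs of finite covers and
their subdivisions finds a common cover.\hfill$\square$\medskip

\noindent{\bf Proof of theorem \ref{groups}.} Closed aspherical 3-manifolds
are determined by their fundamental groups (cf.\ \cite{book}). By the
uniqueness of free product decompositions, two closed prepared manifolds
therefore have isomorphic groups exactly when they have the same $\beta$
and the same aspherical summands, disregarding the orientation of each
summand. So the proof of Lemma~\ref{sum} gives a criterion for
commensurability of the groups, once each cone $\cD(M_i,M'_j)$ is replaced
by $\cD(M_i,M'_j)+\cD(M_i,-M'_j)$. This criterion is decided as
above.\hfill$\square$\medskip

\noindent{\bf Proof of theorem \ref{graph}.} By Proposition~\ref{glue}, we
must show that there is a non-zero balanced weighting if and only if there
is a positive solution. Given such a weighting, put
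$$Y^i_{aa'}=\sum_rm(a,a',r)\,|r|^i,\qquad
Z^{ij}_{\e\e'}=\sum_{x=(\e,\e',\cdot)}w(x)\,|r(x)|^i\,|r(\bar x)|^j .$$
Then (L1) follows from (B), (L2) from (S1), (L3) from (S2) and (\ref{ss}),
and (L4) from Lemma~\ref{charge}. The solution is clearly positive.

Conversely, take a positive solution, which we may assume rational.
Consider a pair $(a,a')$ with $Y^0_{aa'}>0$. By (L4), the numbers $\k_a$
and $\k_{a'}$ are both zero or have the same sign. We attach to the pair a
finite set $R\subset\Q_{>0}$, and linear forms $\ell_\rho(z^0,z^1)$ for
$\rho\in R$. If $\k_a\ne0$, let $R=\{\k_{a'}/\k_a\}$ and $\ell_\rho=z^0$.
If $\k_a=0$, let $R=\{\d,\d^{-1}\}$ and
$$\ell_\d=\frac{z^0-\d z^1}{1-\d^2},\qquad
\ell_{\d^{-1}}=\frac{\d\,(z^1-\d z^0)}{1-\d^2}.$$
In both cases
\begin{equation}\label{mom}
\sum_{\rho\in R}\ell_\rho=z^0,\qquad\sum_{\rho\in R}\rho\,\ell_\rho=z^1
\qquad\hbox{whenever }\k_az^1=\k_{a'}z^0 .
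\end{equation}

Put $m(a,a',\pm\rho)=\ell_\rho(Y^0_{aa'},Y^1_{aa'})$. Let $Z_{\e\e'}$ be a
non-zero quadruple, and let $\rho,\bar\rho$ belong to the sets attached to
the two sides of the torus. There are two labels $(\e,\e',r,\bar r)$ with
$|r|=\rho$ and $|\bar r|=\bar\rho$, one for each sign of $r$. Give each of
them the weight $(\ell_\rho\otimes\ell_{\bar\rho})(Z_{\e\e'})$. All other
weights are zero.

Since the four numbers $Z^{ij}_{\e\e'}$ are positive, these weights are
positive for small rational $\d$. Condition (B) follows from (L1). By (L1)
and (L4), we may apply (\ref{mom}) in the index $j$. Summing over
$\bar\rho$ then turns (L2) into (S1), and (L3) into (S2). In particular
$m\geq 0$. Finally (S3) holds by Lemma~\ref{charge}. So the weighting is
balanced and non-zero.\hfill$\square$\medskip

\noindent{\bf Remark.} The hypothesis of Theorem~\ref{main} is used only to
start the induction in Lemma~\ref{rigid}, and that lemma is false without
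it. If $M=M'$ is the double of an arithmetic manifold $X$, then every
primitive common cover of $X$ with itself doubles to a common cover of $M$
with itself, and these primitive covers have unbounded degree.
Proposition~\ref{glue} still holds for exceptional manifolds, but we do not
know whether its system can be reduced to a finite one.

\end{document}
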